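\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Cay}{Cay}

\title{Percolation thresholds of linear groups\\ satisfy the ascending chain condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
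\maketitle

\begin{abstract}
The critical probability $p_c$ of bond percolation is a basic invariant of a Cayley graph. It depends on the generating set, and its exact value is known in very few cases. Over all finitely generated groups it takes continuum many values.

We determine the order structure of these values for linear groups. For every $d$, the thresholds $p_c<1$ of Cayley graphs of subgroups of $\GL_d(\CC)$ contain no infinite strictly increasing sequence. Together with $0$ they form a closed set, and read in decreasing order they have order type $\omega^\omega$. The order type is $\omega^\omega$ already for the generating sets of any one finitely generated linear group that is not virtually cyclic. Such a group therefore has a generating set of largest threshold, and each threshold comes from finitely many generating sets up to automorphism. This is the percolation counterpart of the theorem of Fujiwara and Sela on growth rates of hyperbolic groups.

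These results rest on a finite description of the level sets of $p_c$. Given $d$ and $p>0$, finitely many group relations decide whether $p_c\ge p$, for all finite subsets of $\GL_d(\CC)$ that do not generate a virtually cyclic group. The proof combines the locality theorem of Easo and Hutchcroft with the Zariski topology, and treats large generating sets by replacing them with algebraic curves. The bound on $d$ cannot be dropped.
\end{abstract}

\section{Introduction}

Let $S$ be a finite generating set of a group. In Bernoulli bond percolation on its Cayley graph, each edge is kept independently with probability $p$. The critical probability $p_c(S)$ is the infimum of the $p$ for which an infinite connected component appears. Benjamini and Schramm \cite{BS96} initiated the systematic study of how this number reflects the geometry of the group.

Several of the qualitative questions about $p_c$ have now been answered. The number itself remains hard to access, and little is known about how it moves when the generating set changes. For example, one would like to know whether a group has a generating set that makes percolation hardest, and whether the threshold determines the generating set up to finitely many choices.

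In this paper we answer both questions positively for finitely generated linear groups in characteristic zero that are not virtually cyclic, and we determine the order type of their sets of thresholds. We begin with the background.

\subsubsection*{Thresholds of Cayley graphs}

Duminil-Copin, Goswami, Raoufi, Severo and Yadin \cite{DGRSY20} proved that $p_c<1$ exactly when the group is not virtually cyclic. Panagiotis and Severo \cite{PS23} showed that the thresholds below $1$ are bounded away from $1$. Martineau and Severo \cite{MS19} proved that a threshold below $1$ increases strictly under a proper quotient. Easo and Hutchcroft \cite{EH23} proved Schramm's locality conjecture, which says that $p_c$ is continuous under local convergence of transitive graphs of superlinear growth. Earlier cases include abelian groups \cite{MT17} and graphs of exponential growth \cite{Hut20}.

The set of all thresholds is large: Kassabov and Pak \cite{KP24} constructed Cayley graphs with continuum many values of $p_c$. It also contains strictly increasing sequences (Proposition~\ref{prop:lamplighter}).

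\subsubsection*{Well-ordered sets of invariants}

By work of J{\o}rgensen and Thurston, the volumes of hyperbolic $3$-manifolds form a well-ordered set of type $\omega^\omega$. Fujiwara and Sela \cite{FS23} found the same phenomenon inside a single group. They proved that the exponential growth rates of a non-elementary hyperbolic group, over all its finite generating sets, are well-ordered, of type at least $\omega^\omega$. They also proved that each rate comes from finitely many generating sets up to automorphism.

This raises the corresponding problem for percolation. Call a finite set or tuple of group elements \emph{elementary} if it generates a virtually cyclic (possibly finite) group. For $d\ge 1$ and a finitely generated group $\Gamma$, put
\begin{align*}
\cP_d&=\{p_c(S): S\subseteq\GL_d(\CC)\text{ finite and non-elementary}\},\\
\cP(\Gamma)&=\{p_c(S): S\text{ a finite generating set of }\Gamma\}.
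\end{align*}
Adding generators lowers $p_c$, so the relevant order is the decreasing one. Are these sets well-ordered by $\ge$, and if so, of which type? We do not know of a place where this problem is stated explicitly for $p_c$, nor of an earlier answer for any group that is not virtually cyclic.

\subsubsection*{New results}

We prove the following.
\begin{itemize}
\item For non-elementary subsets of $\GL_d(\CC)$, the inequality $p_c\ge p$ is decided by a finite list of group relations that depends only on $d$ and $p$.
\item The set $\cP_d$ has no infinite strictly increasing sequence, and each of its values comes from finitely many marked groups.
\item The set $\cP_d\cup\{0\}$ is closed. Both $\cP_d$ and $\cP(\Gamma)$ have order type $\omega^\omega$, for every finitely generated $\Gamma\le\GL_d(\CC)$ that is not virtually cyclic.
\item For a bounded number of generators, the chain condition holds in every equationally Noetherian family of groups. This covers each hyperbolic group, and linear groups of bounded dimension over all fields.
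\end{itemize}

\subsection{A finite list of relations}

Let $F_k$ be the free group on $k$ letters. A $k$-tuple $s$ of group elements \emph{satisfies} a set $R\subseteq F_k$ if $w(s)=1$ for all $w\in R$. We regard a set with at most $k$ elements as a $k$-tuple, by listing it in any order and padding with the identity.

\begin{theorem}\label{th:relations}
For every $d\ge1$ and $p>0$ there are an integer $K$ and finite sets $R_1,\dots,R_m\subseteq F_K$ with the following property. A finite non-elementary set $S\subseteq\GL_d(\CC)$ has $p_c(S)\ge p$ if and only if $|S|\le K$ and $S$ satisfies some $R_j$.
\end{theorem}

Thus, for fixed $d$ and $p$, a bounded number of matrix multiplications, inversions and equality tests decides whether $p_c(S)\ge p$, even when equality holds. The proof does not produce the relations. It starts from the following statement, in which $\overline A$ denotes the Zariski closure.

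\begin{theorem}\label{th:closure}
Let $A\subseteq\GL_d(\CC)^k$ be a set of non-elementary tuples with $p_c\ge p$. Then every tuple in $\overline A$ has $p_c\ge p$.
\end{theorem}

The tuples in $A$ have to be non-elementary. Pairs of roots of unity are dense in $\GL_1(\CC)^2$ and have $p_c=1$, while the pair $(2,3)$ gives the square lattice, which has $p_c=1/2$.

\subsection{Chain condition and order type}

\begin{theorem}\label{th:acc}
For every $d$, the set $\cP_d$ contains no infinite strictly increasing sequence. Each value in $\cP_d$ is attained by only finitely many pairs $(\langle S\rangle,S)$ with $S\subseteq\GL_d(\CC)$, up to isomorphism.
\end{theorem}

\begin{corollary}\label{cor:group}
Let $\Gamma\le\GL_d(\CC)$ be finitely generated and not virtually cyclic. Then every nonempty collection of finite generating sets of $\Gamma$ has a member of largest threshold. Each threshold is attained by finitely many generating sets up to automorphisms of $\Gamma$.
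\end{corollary}

The corollary is immediate, since an isomorphism between two pairs $(\Gamma,S)$ and $(\Gamma,S')$ is an automorphism of $\Gamma$. Thresholds do accumulate from above, and we determine to what extent.

\begin{theorem}\label{th:type}
The set $\cP_d\cup\{0\}$ is closed in $\RR$. Ordered by $\ge$, the set $\cP_d$ has order type $\omega^\omega$, and so does $\cP(\Gamma)$ for every $\Gamma$ as in Corollary~\ref{cor:group}.
\end{theorem}

Two parts of the method have precedents. Christandl, Hoeberechts, Nieuwboer, Vrana and Zuiddam \cite{CHNVZ24} pass from Zariski-closed level sets to a well-ordered and closed set of values, by Noetherianity and Baire category, in the case of asymptotic tensor rank. We use the same two tools. Fujiwara and Sela \cite{FS23} combine limit groups with continuity and strict monotonicity of growth, and Proposition~\ref{prop:en} follows their scheme.

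\subsection{Large generating sets}

The Zariski topology handles a fixed number of generators. To cover all generating sets at once we need one more result.

\begin{theorem}\label{th:large}
For every $d\ge1$ and $p>0$ there is a $K$ such that every finite non-elementary set $S\subseteq\GL_d(\CC)$ with $|S|>K$ has $p_c(S)<p$.
\end{theorem}

This is a qualitative special case of the bound $p_c\le C/\deg$ conjectured in \cite{EH23}. We need only this case, and we deduce it from Theorem~\ref{th:closure}. Polynomials of bounded degree that vanish on a large finite set also vanish on a curve. So a lower bound on the threshold of a large set passes to tuples of points on a curve. For generic points of a curve we show that percolation is easy.

\subsection{Preliminaries}\label{sec:prelim}

\paragraph{Marked groups.}
For a tuple $s=(s_1,\dots,s_k)$ in a group, $\Cay(s)$ is the simple graph with vertex set $\langle s\rangle$ and edges $\{g,gs_j\}$ for $s_j\neq1$. We write $p_c(s)$ for its critical probability, with $p_c=1$ for finite graphs. The degree is at most $2k$, so $p_c(s)\ge 1/(2k)$. Adding entries to $s$ cannot increase $p_c$, because the old graph is a subgraph of the new one.

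The graph depends only on the \emph{kernel} $N_s=\{w\in F_k:w(s)=1\}$. So $p_c(N)$ is defined for every normal subgroup $N\le F_k$, and we call $N$ elementary if $F_k/N$ is virtually cyclic. We write $N_i\to N$ if, for each $w\in F_k$ and all large $i$, we have $w\in N_i$ exactly when $w\in N$. This implies local convergence of the Cayley graphs. By a diagonal argument, every sequence of normal subgroups of $F_k$ has a convergent subsequence.

\paragraph{Results on percolation.}
We use three theorems, stated here for normal subgroups of $F_k$.
\begin{enumerate}[(P1)]
\item \emph{Non-triviality} \cite{DGRSY20}. We have $p_c(N)<1$ if and only if $N$ is non-elementary.
\item \emph{Monotonicity} \cite{BS96,MS19}. If $N\subseteq N'$, then $p_c(N)\le p_c(N')$. If $N\subsetneq N'$ and $p_c(N)<1$, then $p_c(N)<p_c(N')$.
\item \emph{Locality} \cite{EH23}. If $N_i\to N$ and all $N_i$ are non-elementary, then $p_c(N_i)\to p_c(N)$.
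\end{enumerate}
For (P1) and (P3), recall that a finitely generated group has superlinear growth if and only if it is not virtually cyclic. For (P2), the group $N'/N$ acts freely on the first Cayley graph, and the quotient graph is the second.

\paragraph{Results on linear groups.}
Let $\Sigma\subseteq\GL_d(\CC)$ be a finite symmetric set containing $1$.
\begin{enumerate}[(L1)]
\item \emph{Strong Tits alternative} \cite{Bre08}. There is an $\ell=\ell(d)$ such that, if $\langle\Sigma\rangle$ is not virtually solvable, then two elements of $\Sigma^\ell$ generate a nonabelian free group.
\item \emph{Theorems of Mal'cev and Platonov} \cite[Chapters 3 and 10]{Weh73}. There is a $J=J(d)$ such that every virtually solvable subgroup of $\GL_d(\CC)$ has a subgroup of index at most $J$ that is conjugate to a group of upper triangular matrices.
\end{enumerate}

\section{A fixed number of generators}

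In this section $d$ and $k$ are fixed. We attach a marked group to each irreducible family of tuples and use it to prove Theorem~\ref{th:closure}. Then we draw the consequences of Noetherianity. In $\GL_d(\CC)^k$, the words closed and dense refer to the Zariski topology.

\subsection{Generic groups}

Let $X\subseteq\GL_d(\CC)^k$ be closed and irreducible. Define
\[
N_X=\bigcap_{s\in X}N_s,\qquad p_c(X)=p_c(N_X).
\]
By (P2), we have $p_c(X)\le p_c(s)$ for all $s\in X$.

For $w\notin N_X$, the set $\{s\in X:w(s)=1\}$ is a proper closed subset of $X$. By the Baire category theorem, countably many such sets do not cover $X$. Hence some $s\in X$ has $N_s=N_X$. We call such a point \emph{very general}. In particular, $p_c(X)$ is the threshold of a tuple in $X$.

\begin{lemma}\label{lem:sequence}
Let $(X_a)$ be a family of closed irreducible subsets of $X$ whose union is dense in $X$. Then there is a sequence $a_1,a_2,\dots$ with $N_{X_{a_i}}\to N_X$.
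\end{lemma}
\begin{proof}
We have $N_X\subseteq N_{X_a}$ for all $a$. Enumerate the words outside $N_X$ as $w_1,w_2,\dots$. Since $X$ is irreducible, the set of $s\in X$ at which at least one of $w_1,\dots,w_i$ equals $1$ is a proper closed subset. By density, some $X_{a_i}$ is not contained in it. Then none of $w_1,\dots,w_i$ lies in $N_{X_{a_i}}$.
\end{proof}

\subsection{Zariski closures}

\begin{proof}[Proof of Theorem~\ref{th:closure}]
Let $X$ be an irreducible component of $\overline A$. Then $A\cap X$ is dense in $X$. Lemma~\ref{lem:sequence}, applied to the points of $A\cap X$, gives $s^{(i)}\in A$ with $N_{s^{(i)}}\to N_X$. These tuples are non-elementary, so (P3) gives $p_c(X)=\lim_i p_c(s^{(i)})\ge p$. Every $s\in X$ has $p_c(s)\ge p_c(X)$.
\end{proof}

For $p>0$, let $V_k(p)$ be the closure of the set of non-elementary $k$-tuples with $p_c\ge p$. By Theorem~\ref{th:closure}, every tuple in $V_k(p)$ has $p_c\ge p$.

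\begin{corollary}\label{cor:relations-k}
There are finite sets $R_1,\dots,R_m\subseteq F_k$ such that a non-elementary tuple $s\in\GL_d(\CC)^k$ has $p_c(s)\ge p$ if and only if it satisfies some $R_j$.
\end{corollary}
\begin{proof}
Let $X_1,\dots,X_m$ be the irreducible components of $V_k(p)$. By Noetherianity, there is a finite set $R_j\subseteq N_{X_j}$ such that every tuple in $\GL_d(\CC)^k$ that satisfies $R_j$ satisfies all of $N_{X_j}$.

If $s$ is non-elementary and $p_c(s)\ge p$, then $s$ lies in some $X_j$ and so satisfies $R_j$. Conversely, if $s$ satisfies $R_j$, then $N_{X_j}\subseteq N_s$, and (P2) gives $p_c(s)\ge p_c(X_j)\ge p$.
\end{proof}

\subsection{The chain condition}

Write $\cQ_k=\{p_c(s):s\in\GL_d(\CC)^k\text{ non-elementary}\}$.

\begin{corollary}\label{cor:acc-k}
The set $\cQ_k$ has no infinite strictly increasing sequence. For each $p\in\cQ_k$, the tuples in $\GL_d(\CC)^k$ with $p_c=p$ have finitely many kernels.
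\end{corollary}
\begin{proof}
Let $p<p'$ be in $\cQ_k$. Then $V_k(p')\subseteq V_k(p)$, and the inclusion is strict because a tuple of threshold $p$ lies in $V_k(p)\setminus V_k(p')$. An infinite increasing sequence would thus give an infinite strictly descending chain of closed sets, which is impossible.

Now let $p_c(s)=p\in\cQ_k$, and let $X$ be a component of $V_k(p)$ containing $s$. Then $p\le p_c(X)\le p_c(s)=p<1$. The strict part of (P2) forces $N_s=N_X$, and there are finitely many components.
\end{proof}

This corollary extends beyond complex matrices. A family of groups is \emph{equationally Noetherian} if, for every $k$, every $R\subseteq F_k$ has a finite subset $R_0$ such that each $k$-tuple in a group of the family that satisfies $R_0$ also satisfies $R$. The groups $\GL_d(\mathbb F)$, with $d$ fixed and $\mathbb F$ any field, form such a family by Hilbert's basis theorem over $\ZZ$. So does any single hyperbolic group \cite{Sel09,RW19}.

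\begin{proposition}\label{prop:en}
Fix $k$ and an equationally Noetherian family. There is no infinite sequence of non-elementary $k$-tuples in groups of the family that has pairwise distinct kernels and non-decreasing thresholds.
\end{proposition}
\begin{proof}
Suppose that $N_1,N_2,\dots$ are the kernels of such a sequence. Pass to a subsequence with $N_i\to N$. Take a finite subset of $N$ that implies all of $N$ in the family. It lies in $N_i$ for large $i$, so $N\subseteq N_i$ for large $i$. This inclusion is strict for all but at most one $i$. By (P1) and (P2), $p_c(N)<p_c(N_i)$ for large $i$. A non-decreasing sequence with this property cannot converge to $p_c(N)$, which contradicts (P3).
\end{proof}

\section{Generating sets of unbounded size}

We now prove Theorem~\ref{th:large}, and with it Theorems~\ref{th:relations} and~\ref{th:acc}. Theorem~\ref{th:closure} applies only to non-elementary tuples of fixed length, so we first show that a large non-elementary set contains a small one. Next we bound the threshold of generic points on a curve. The last subsection combines the two.

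\subsection{Small non-elementary subsets}

\begin{lemma}\label{lem:triangular}
Let $T$ be a finite set of invertible upper triangular complex matrices. If every subset of $T$ with at most four elements is elementary, then $T$ is elementary.
\end{lemma}
\begin{proof}
Let $H=\langle T\rangle$. Suppose first that $H$ is abelian. Any two elements of $T$ are linearly dependent in $H\otimes\QQ$. So $H$ has rank at most one and is virtually cyclic.

Otherwise $u=[a,b]\ne1$ for some $a,b\in T$. The matrix $u$ is unipotent, so it has infinite order. Let
\[
U=\{\exp(q\log u):q\in\QQ\}\cong\QQ .
\]
Take $x,y\in T$. The group $H'=\langle a,b,x,y\rangle$ is virtually cyclic, so $\langle u\rangle$ has finite index in it. Hence every $v\in H'$ has a positive power in $\langle u\rangle$. If $v$ is unipotent, taking logarithms shows that $v\in U$. This applies to $xux^{-1}$ and to $[x,y]$.

We conclude that every element of $T$ normalizes $U$ and has a positive power in $U$, and that the elements of $T$ commute modulo $U$. Thus $H/(H\cap U)$ is an abelian group generated by finitely many elements of finite order, so it is finite. Then $H\cap U$ is a finitely generated subgroup of $\QQ$, hence cyclic.
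\end{proof}

\begin{lemma}\label{lem:small}
There is an $n_0=n_0(d)$ such that every finite non-elementary set $S\subseteq\GL_d(\CC)$ has a non-elementary subset with at most $n_0$ elements.
\end{lemma}
\begin{proof}
Let $\Sigma=S\cup S^{-1}\cup\{1\}$ and $\ell'=\max(\ell,2J-1)$, with $\ell$ and $J$ as in (L1) and (L2). It suffices to find a non-elementary set of at most four elements of $\Sigma^{\ell'}$. Indeed, these are words in at most $4\ell'$ elements of $S$, and subgroups of virtually cyclic groups are virtually cyclic.

If $\langle S\rangle$ is not virtually solvable, use (L1). Otherwise (L2) gives a triangularizable subgroup $H$ of index at most $J$. This subgroup is not virtually cyclic. By Schreier's lemma it is generated by $H\cap\Sigma^{2J-1}$. Apply Lemma~\ref{lem:triangular} to this set, after conjugating it into triangular form.
\end{proof}

\subsection{Generators on a curve}

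Let $u_n(k)$ be the probability that two independent uniform words of length $n$ over $\{1,\dots,k\}$ contain each letter equally often. Put $U(k)=\sum_{n\ge1}u_n(k)$. With $\varphi(\theta)=k^{-1}\sum_{j=1}^k e^{2\pi i\theta_j}$, orthogonality gives
\begin{equation}\label{eq:un}
u_n(k)=\int_{[0,1]^k}|\varphi(\theta)|^{2n}\,d\theta .
\end{equation}

\begin{lemma}\label{lem:U}
We have $U(k)\to0$ as $k\to\infty$ through multiples of $4$.
\end{lemma}
\begin{proof}
At most $n!$ words have given letter counts, so $u_n(k)\le n!/k^n$, which tends to $0$ for each fixed $n$. Merging the letters into four classes of equal size gives $u_n(k)\le u_n(4)$. The number $u_n(4)$ is at most the largest probability in the uniform multinomial distribution with four classes and $n$ trials, which is $O(n^{-3/2})$. The claim follows by dominated convergence.
\end{proof}

\begin{proposition}\label{prop:curve}
Let $Y\subseteq\GL_d(\CC)$ be a closed irreducible curve, and let $y=(y_1,\dots,y_{2k})$ be a very general point of $Y^{2k}$. Then $p_c(y)\le2\sqrt{U(k)}$.
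\end{proposition}

It is essential that the bound does not depend on $Y$. Put $z_j=y_{2j-1}^{-1}y_{2j}$ for $1\le j\le k$. For a word $i=(i_1,\dots,i_n)$ over $\{1,\dots,k\}$, write $z_i=z_{i_1}\cdots z_{i_n}$. We first show that these products collide no more often than letter counts do. The use of H\"older's inequality here is standard in Littlewood--Offord theory \cite{Hal77}.

\begin{lemma}\label{lem:collision}
In the setting of Proposition~\ref{prop:curve}:
\begin{enumerate}[\upshape(a)]
\item words $i,i'$ of different lengths have $z_i\ne z_{i'}$;
\item independent uniform words $I,I'$ of length $n$ have $\PP(z_I=z_{I'})\le u_n(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $y$ is very general, a relation $z_i=z_{i'}$ holds identically on $Y^{2k}$. Fix $y_0\in Y$ and set all the odd-numbered entries equal to $y_0$. We see that the relation remains true when $z_1,\dots,z_k$ are replaced by arbitrary points of the curve $Z=y_0^{-1}Y$.

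The curve $Z$ contains $1$. For $m\ge1$, the map $x\mapsto x^m$ has invertible differential at $1$, so $1$ is an isolated solution of $x^m=1$. Hence $Z$ is not contained in the solution set, and it contains only finitely many solutions. As $Z$ is uncountable, it has a smooth point $z$ of infinite order. Replacing every $z_j$ by $z$ proves (a).

For (b), choose a local parametrization $z(\eps)=z+\eps v+O(\eps^2)$ of $Z$ with $v\ne0$. Suppose that $z_i=z_{i'}$ for two words of length $n$. Fix $j$, replace $z_j$ by $z(\eps)$ and all other letters by $z$, and differentiate at $\eps=0$. This gives
\[
\sum_{t=1}^n\bigl(\mathbf 1[i_t=j]-\mathbf 1[i'_t=j]\bigr)\,z^{t-1}vz^{n-t}=0 .
\]
The $n$ matrices $z^{t-1}vz^{n-t}$ are nonzero. So some $\QQ$-linear map $\Mat_d(\CC)\to\QQ$ sends them to nonzero integers $a_1,\dots,a_n$, which do not depend on $i$, $i'$ or $j$. Letting $j$ vary, we obtain
\[
\sum_{t=1}^n a_t(e_{i_t}-e_{i'_t})=0\quad\text{in }\ZZ^k ,
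\]
where $e_1,\dots,e_k$ is the standard basis. By orthogonality and H\"older's inequality, the probability that $I,I'$ satisfy this equation is
\[
\int_{[0,1]^k}\prod_{t=1}^n|\varphi(a_t\theta)|^2\,d\theta
\le\prod_{t=1}^n\Bigl(\int_{[0,1]^k}|\varphi(a_t\theta)|^{2n}\,d\theta\Bigr)^{1/n}.
\]
Multiplication by a nonzero integer preserves Haar measure on $\RR^k/\ZZ^k$. By \eqref{eq:un}, the right-hand side therefore equals $u_n(k)$.
\end{proof}

The rest of the proof is the second moment argument for oriented percolation, as in Cox and Durrett \cite{CD83}.

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
We may assume that $2\sqrt{U(k)}<1$. Fix $q$ with $\sqrt{U(k)}<q<1/2$, and put $r=q^2$. Let $\Gamma=\langle y\rangle$. For $h\in\Gamma$ and $1\le l\le2k$, let $\xi(h,l)$ be independent Bernoulli variables of mean $q$. Call an edge of $\Cay(y)$ open if it equals $\{h,hy_l\}$ for some pair with $\xi(h,l)=1$.

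Since $y$ is very general, $y_l\ne1$, and $y_l\ne y_{l'}^{\pm1}$ for $l\neq l'$. So each edge comes from at most two pairs $(h,l)$. The edges are therefore open independently, each with probability at most $2q$. We show that the identity lies in an infinite open cluster with positive probability. This gives $p_c(y)\le2q$, and the proposition follows by letting $q$ decrease to $\sqrt{U(k)}$.

A \emph{step} is a pair $(g,j)\in\Gamma\times\{1,\dots,k\}$. Call it open if $\xi(h,2j-1)=\xi(h,2j)=1$, where $h=gy_{2j-1}^{-1}$. In that case $g,h,gz_j$ is an open path. Different steps use different variables, so the steps are open independently with probability $r$.

Call a word $i$ of length $n$ open if all its steps $(z_{i_1}\cdots z_{i_{t-1}},i_t)$, for $1\le t\le n$, are open. Let $W_n$ be the number of open words of length $n$. By Lemma~\ref{lem:collision}(a), the steps of a word are distinct, so $\EE W_n=(kr)^n$. By the same statement, two words can share a step only at the same time $t$, and their products up to time $t$ then agree.

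Take independent uniform infinite words $I,I'$. Set
\[
D_t=(z_{I_1}\cdots z_{I_t})^{-1}z_{I'_1}\cdots z_{I'_t},
\]
and let $M$ be the number of $t\ge1$ with $D_t=1$. Two words with $m$ shared steps are both open with probability $r^{2n-m}$. Hence
\[
\frac{\EE W_n^2}{(\EE W_n)^2}\le\EE\,r^{-M}.
\]
We have $D_0=1$ and $D_t=z_{I_t}^{-1}D_{t-1}z_{I'_t}$, so $(D_t)$ is a Markov chain. Thus $\PP(M\ge m)=\rho^m$, where $\rho$ is the probability of returning to $1$. Lemma~\ref{lem:collision}(b) and a union bound give $\rho\le U(k)<r$. It follows that $\EE\,r^{-M}\le(1-\rho/r)^{-1}$.

By the Cauchy--Schwarz inequality, $\PP(W_n>0)\ge1-\rho/r$ for all $n$. These events decrease with $n$. So with positive probability there are open words of every length. By Lemma~\ref{lem:collision}(a), their endpoints give infinitely many vertices in the open cluster of the identity.
\end{proof}

\subsection{From large sets to curves}

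We use the B\'ezout inequality in the following form \cite{Hei83}: the common zero set in $\CC^n$ of any family of polynomials of degree at most $D$, where $D\ge1$, has at most $D^n$ irreducible components.

\begin{proof}[Proof of Theorem~\ref{th:large}]
By Lemma~\ref{lem:U}, choose $k$ with $2\sqrt{U(k)}<p$. Let $n_0$ be as in Lemma~\ref{lem:small}, and put $V=V_{n_0+2k}(p)$. Inside $\GL_d(\CC)^{n_0+2k}$, the set $V$ is defined by finitely many polynomials $f_1,\dots,f_b$ in the matrix entries. Let $D\ge1$ bound their degrees, and put $K=D^{d^2}$. This number depends only on $d$ and $p$.

Suppose that $S$ is non-elementary, $|S|>K$ and $p_c(S)\ge p$. Choose a non-elementary tuple $t\in S^{n_0}$. For every $y\in S^{2k}$, the tuple $(t,y)$ is non-elementary and has $p_c(t,y)\ge p_c(S)\ge p$. Thus each $f_j(t,\cdot)$ vanishes on $S^{2k}$.

Let $\widehat S\subseteq\Mat_d(\CC)$ be the common zero set of all polynomials of degree at most $D$ that vanish on $S$. Each $f_j(t,\cdot)$ has degree at most $D$ in each of its $2k$ matrix arguments. Enlarging the range of one argument at a time from $S$ to $\widehat S$, we find that it vanishes on $\widehat S^{\,2k}$.

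The set $\widehat S$ contains $S$ and has at most $K$ components. So some point of $S$ lies on a component of positive dimension, and hence on an irreducible curve in $\widehat S$. Let $Y$ be the intersection of this curve with $\GL_d(\CC)$. Then $\{t\}\times Y^{2k}\subseteq V$. For a very general $y\in Y^{2k}$, Theorem~\ref{th:closure} and Proposition~\ref{prop:curve} give
\[
p\le p_c(t,y)\le p_c(y)\le2\sqrt{U(k)}<p ,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:relations} and~\ref{th:acc}]
Given $p>0$, take $K$ from Theorem~\ref{th:large}. Every non-elementary set with $p_c\ge p$ can be written as a $K$-tuple. So Theorem~\ref{th:relations} follows from Corollary~\ref{cor:relations-k}, and
\begin{equation}\label{eq:segment}
\cP_d\cap[p,1)\subseteq\cQ_K\subseteq\cP_d .
\end{equation}
An increasing sequence in $\cP_d$ is bounded below by its first term, which is positive. Both statements of Theorem~\ref{th:acc} now follow from Corollary~\ref{cor:acc-k}.
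\end{proof}

\section{Accumulation points and order type}

In this section we prove Theorem~\ref{th:type}. For the upper bound, we show that each passage to an accumulation point raises the dimension of a family of tuples. For the lower bound, we add generators that are powers of one element. We end with an example in which $d$ is unbounded.

For a closed set $C\subseteq\RR$, let $C'$ be its set of accumulation points, and let $C^{(j)}$ be the $j$-fold iterate. A compact set $C$ that is well-ordered by $\ge$ is homeomorphic to its order type $\alpha$ with the order topology. So for $j\ge1$, the set $C^{(j)}$ is nonempty exactly when $\alpha>\omega^j$.

\subsection{Closedness and the upper bound}

Fix $k$. For $j\ge0$, let $\cQ_{k,j}$ be the set of values $p_c(X)<1$, where $X\subseteq\GL_d(\CC)^k$ is closed and irreducible of dimension at least $j$. Points are irreducible, and each $p_c(X)$ is attained at a very general point. Hence $\cQ_{k,0}=\cQ_k$.

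\begin{lemma}\label{lem:dimension}
Every accumulation point of $\cQ_{k,j}$ in $\RR$ lies in $\cQ_{k,j+1}$.
\end{lemma}
\begin{proof}
Let $p_c(X_i)<1$ be pairwise distinct and converge to $p$, with $\dim X_i\ge j$. By Noetherianity, there is a closed set $X$ that is minimal among those containing $X_i$ for infinitely many $i$. It is irreducible, because each $X_i\subseteq X$ lies in one of its finitely many components. Discard the $X_i$ that are not contained in $X$. The remaining ones are pairwise distinct, so $\dim X\ge j+1$.

If $w\in N_X$, then $w\in N_{X_i}$ for all $i$. If $w\notin N_X$, then $\{s\in X:w(s)=1\}$ is a proper closed subset of $X$. By minimality it contains only finitely many $X_i$. Thus $N_{X_i}\to N_X$, and (P3) gives $p=p_c(X)$. Finally, $p_c(X)\le p_c(X_i)<1$ by (P2).
\end{proof}

The lemma shows that $\cQ_k$ is compact and that $\cQ_k^{(j)}\subseteq\cQ_{k,j}$. The latter set is empty for $j>kd^2$. So $\cQ_k$ has order type at most $\omega^{kd^2+1}$.

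By \eqref{eq:segment}, every positive accumulation point of $\cP_d$ lies in $\cP_d$. Hence $\cP_d\cup\{0\}$ is closed. Also by \eqref{eq:segment}, each initial segment $\cP_d\cap[p,1)$ with $p>0$ has order type less than $\omega^\omega$. These segments exhaust $\cP_d$, so its order type is at most $\omega^\omega$.

\subsection{The lower bound}

Let $\Gamma\le\GL_d(\CC)$ be finitely generated and not virtually cyclic. By Schur's theorem, a finitely generated linear torsion group is finite, so $\Gamma$ has an element $g$ of infinite order. Replace $g$ by a power that lies in the identity component of the Zariski closure of $\langle g\rangle$. Then the Zariski closure $T$ of $\langle g\rangle$ is irreducible of positive dimension. Let $C$ be the closure of $\cP(\Gamma)$ in $\RR$.

\begin{lemma}\label{lem:lower}
For every $j\ge0$ and every tuple $t$ that generates $\Gamma$, we have $p_c(\{t\}\times T^j)\in C^{(j)}$.
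\end{lemma}
\begin{proof}
We use induction on $j$. The case $j=0$ is the definition of $\cP(\Gamma)$. For the inductive step, put
\[
X=\{t\}\times T^{j+1},\qquad X_a=\{(t,g^a)\}\times T^j\quad(a\in\ZZ).
\]
The tuple $(t,g^a)$ generates $\Gamma$, so $p_c(X_a)\in C^{(j)}$ by the induction hypothesis. The kernels $N_X$ and $N_{X_a}$ are non-elementary, since their quotient groups contain $\Gamma$.

Write $g^a$ as a word $w$ in $t$. The relation saying that the entry following $t$ equals $w(t)$ holds on $X_a$. It does not hold on $X$, because $T$ is infinite. So $N_X\subsetneq N_{X_a}$, and (P1) and (P2) give $p_c(X)<p_c(X_a)$.

The union of the $X_a$ is dense in $X$. By Lemma~\ref{lem:sequence} and (P3), $p_c(X_{a_i})\to p_c(X)$ along some sequence $(a_i)$. Hence $p_c(X)$ is an accumulation point of $C^{(j)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:type}]
Closedness and the upper bound were proved above, and $\cP(\Gamma)\subseteq\cP_d$. The compact set $C\subseteq\cP_d\cup\{0\}$ is well-ordered by $\ge$. By Lemma~\ref{lem:lower}, its order type exceeds $\omega^j$ for every $j$.

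The points of $C$ in successor positions are isolated in $C$, so they belong to $\cP(\Gamma)$. The successor ordinals below $\omega^j$ have order type $\omega^j$ for $j\ge1$. Thus $\cP(\Gamma)$ has order type at least $\omega^j$ for every $j$, and so exactly $\omega^\omega$. Taking for $\Gamma$ the group of scalar matrices generated by $2$ and $3$ gives the same conclusion for $\cP_d$.
\end{proof}

\subsection{Unbounded dimension}

\begin{proposition}\label{prop:lamplighter}
The union $\bigcup_d\cP_d$ contains an infinite strictly increasing sequence, coming from two-generated virtually free groups.
\end{proposition}
\begin{proof}
Consider the marked groups
\[
G_n=\langle a,t\mid a^2,\ [a,t^jat^{-j}]\ \ (1\le j\le n)\rangle .
\]
Each is an HNN extension of the finite group $(\ZZ/2)^{n+1}$. So it is virtually free, and in particular linear over $\CC$. The kernels increase to the kernel of the lamplighter group $L=(\ZZ/2)\wr\ZZ$, and therefore converge to it.

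The group $L$ is not virtually free, since it has an infinite torsion subgroup. So $L$ and all $G_n$ are not virtually cyclic, and each map $G_n\to L$ is a proper quotient. By (P1)--(P3), we have $p_c(G_n)<p_c(L)$ and $p_c(G_n)\to p_c(L)$. A subsequence is strictly increasing.
\end{proof}

\section{Discussion and open problems}

We close with some questions that our arguments do not answer.

\begin{itemize}
\item \textbf{Other families of groups.} Proposition~\ref{prop:en} gives the chain condition for a bounded number of generators in any equationally Noetherian family. Removing that bound requires only the conclusion of Theorem~\ref{th:large} for the family, and the general estimate $p_c\le C/\deg$ conjectured in \cite{EH23} would supply it. Our proof of Theorem~\ref{th:large} uses characteristic zero in Lemmas~\ref{lem:triangular}, \ref{lem:small} and~\ref{lem:collision}.

\item \textbf{Effective relations.} The sets $R_j$ in Theorem~\ref{th:relations} come from Noetherianity, and we have no bound on the lengths of their words. Can they be computed from $d$ and a rational number $p$? The same issue makes the constant in Theorem~\ref{th:large} ineffective.

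\item \textbf{Extremal generating sets.} Corollary~\ref{cor:group} gives a largest threshold for each $\Gamma$ and a gap below it, but it identifies neither. It would be interesting to determine $\max\cP(\Gamma)$ for surface groups and for $\mathrm{SL}_3(\ZZ)$, and to understand how $\max\cP_d$ depends on $d$.

\item \textbf{Sharp accumulation depth.} Lemma~\ref{lem:dimension} bounds the number of nonempty derived sets of $\cQ_k$ by $kd^2+1$. This count includes directions, such as conjugation, that do not change the marked group. What is the exact order type of $\cQ_k$ as a function of $k$ and $d$?
\end{itemize}

\end{document}
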